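\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\mc}{\mathcal}
\newcommand{\bF}{\mathbb F}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\Aff}{\mathbf A}
\newcommand{\PP}{\mathbf P}
\newcommand{\Gm}{\mathbf G_{\rm m}}
\newcommand{\BB}{\mathbf B}
\newcommand{\sC}{\mathsf C}
\newcommand{\sN}{\mathsf N}
\newcommand{\sR}{\mathsf R}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Moments of quadratic twists in even characteristic]
{Moments of quadratic twists of $L$-functions in even characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11M38, 11M50, 11G40, 14F20}
\keywords{$L$-functions, Moments, Quadratic twists, Wild ramification}

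\begin{abstract}
Let $k=\bF_q(T)$ with $q$ a power of $2$. Let $\rho_1,\dots,\rho_r$ be pure, Lie-irreducible $\ell$-adic Galois representations of $k$ whose determinants have order at most $2$. Their ramification is arbitrary. We prove the asymptotic formula of Conrey, Farmer, Keating, Rubinstein and Snaith, with a power saving, for the mean value of $\prod_aL(s_a,\rho_a\otimes\chi)$ over quadratic characters $\chi$ of growing conductor. Here $q$ is fixed, and is assumed to exceed a constant which does not change under extension of the constant field. As applications, we obtain all moments of the central values of quadratic twists of a non-isotrivial elliptic curve in characteristic two, a simultaneous non-vanishing theorem, and all moments of quadratic Dirichlet $L$-functions.
\end{abstract}
\maketitle

\section{Introduction}
Averages of quadratic $L$-functions go back to Gauss's conjectures on class numbers, whose proof was completed by Siegel \cite{Si}. At the central point, Jutila \cite{Ju} found the first two moments of $L(\frac12,\chi_d)$ and Soundararajan \cite{So} the third. For the quadratic twists of a modular form, the second moment was obtained unconditionally by Li \cite{Li}. Keating and Snaith \cite{KS} predicted the leading term of every moment. The recipe of Conrey, Farmer, Keating, Rubinstein and Snaith \cite{CFKRS} predicts the whole main term for the quadratic twists of any $L$-function.

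Now let $k=\bF_q(T)$, and suppose first that $q$ is odd. The first moment is due to Hoffstein and Rosen \cite{HR}. Andrade and Keating \cite{AK} formulated the moment conjecture, and Florea \cite{Fl1,Fl2} treated the moments up to the fourth. The first two moments of quadratic twists of an elliptic curve were computed in \cite{BFKR}. Bergstr\"om, Diaconu, Petersen and Westerland \cite{BDPW} and Miller, Patzt, Petersen and Randal-Williams \cite{MPPRW} proved the conjecture for every moment of quadratic Dirichlet $L$-functions when $q$ is large. Their proof passes to characteristic zero and the homology of braid groups, which is possible because the ramification is tame.

When $q$ is even, every ramified quadratic character is wildly ramified. Chen \cite{Ch} averaged the $L$-functions of quadratic orders, and Bae and Jung \cite{BJ} obtained the first moment over quadratic fields of given genus. Prime conductors were studied in \cite{ABJ}, and MacMillan \cite{Ma} stated the conjecture for all moments.

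The aim of this paper is to prove the moment conjecture in even characteristic for quadratic twists of $L$-functions of any degree and with any ramification (Theorem \ref{main}). The main example is a non-isotrivial elliptic curve (Corollary \ref{ell}). The trivial representation gives the families of \cite{BJ} (Corollary \ref{dir}). As in \cite{BDPW,MPPRW}, $q$ must be large, and our bound for it depends on the representations. We also assume Lie-irreducibility, which excludes Artin representations of degree greater than one.

The proof stays in characteristic two. An Artin--Schreier character with very small polar parts is a product of local ones. From this we construct a commutative differential graded algebra, and a module over it which computes the moments. Purity and Artin's vanishing theorem bound their generators, and a monodromy argument determines where the module is supported. It follows that the $r$-th moment approximately satisfies a linear recurrence of order $2^r$ in the genus. Its $2^r$ characteristic roots give the $2^r$ terms of the recipe.

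Several ingredients come from earlier work. The combination of vanishing with exponential Betti bounds is that of \cite{EVW,Sa1}. Purity of stalks by contraction is applied to multiple Dirichlet series in \cite{Sa2}. Sheaves attached to twisted commutative algebras appear in \cite{Ho}, and the weight spectral sequence serves as an algebraic model in \cite{Mo}. The passage from a vanishing line for generators to stability follows the topological arguments of \cite{GKRW,MPPRW}.

\section{Statement of results}
\subsection{Some background}
Let $q$ be a power of $2$ and $k=\bF_q(T)$. For a place $v$ put $|v|=q^{\deg v}$, and let $\Fr_v$ be a geometric Frobenius. We fix an odd prime $\ell$ and an isomorphism $\Ql\simeq\mathbb C$. The Artin--Schreier sheaf of a function $\varphi$ is written $\mc L(\varphi)$.

\subsection{Quadratic function fields in even characteristic}
The characters of $k$ of order at most $2$ are the characters $\chi_u$ of the equations $X^2+X=u$, with $u\in k/\wp(k)$ and $\wp(w)=w^2+w$. Their conductors have the form $2M$, with $M$ an effective divisor on $\PP^1$. Those of conductor at most $2M$ form the group $H^0(\mc O(2M))/\wp H^0(\mc O(M))$, of order $2q^{\deg M}$. A conductor of degree $2m>0$ corresponds to a quadratic field of genus $m-1$ (see \cite[\S2]{BJ}).

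Fix a finite set $S$ of places and signs $\eta=(\eta_v)_{v\in S}$. For $m\ge1$, let $\mc X_m$ be the set of quadratic characters $\chi$ with conductor of degree $2m$ which are unramified at $S$ and satisfy $\chi(v)=\eta_v$ for $v\in S$.

\subsection{Twisted $L$-functions}
We call a lisse $\Ql$-sheaf $\rho$ on $U=\PP^1-S$ \emph{admissible} if
\begin{enumerate}
\item it is pointwise pure of weight $0$ and $(\det\rho)^2=1$;
\item it is Lie-irreducible, that is, the identity component of its geometric monodromy group acts irreducibly.
\end{enumerate}
Examples are the trivial sheaf and the normalized symmetric powers of $H^1$ of a non-isotrivial elliptic curve. With $y=q^{1/2-s}$, put
\[
\Lambda(y,\rho\otimes\chi)=\prod_v\det\big(1-(y/\sqrt q)^{\deg v}\Fr_v\mid(\rho\otimes\chi)^{I_v}\big)^{-1}.
\]
If $\rho$ has rank $d$ and conductor $\mathfrak f$, and $\chi\in\mc X_m$, this is a polynomial of degree $N(m)=2d(m-1)+\deg\mathfrak f$, and
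\begin{equation}\label{FE}
\Lambda(y,\rho\otimes\chi)=\varepsilon\,y^{N(m)}\Lambda(y^{-1},\rho^\vee\otimes\chi).
\end{equation}
The root number $\varepsilon$ depends only on $\rho$ and $\eta$. To see this, compare it with $\varepsilon(\chi)^d=1$ by the product formula \cite{La}. The only other factor involving $\chi$ is the value of $\det\rho$ at the conductor $2M$, which is $1$.

Let $\rho=(\rho_1,\dots,\rho_r)$ be admissible sheaves, with ranks $d_a$, degrees $N_a(m)$ and root numbers $\varepsilon_a$. For $y=(y_1,\dots,y_r)$ put
\[
L_v^{\pm}=\prod_a\det\big(1\mp(y_a/\sqrt q)^{\deg v}\Fr_v\mid\rho_a^{I_v}\big)^{-1},
\]
\[
Z(\rho;y)=\prod_{v\in S}L_v^{\eta_v}\prod_{v\notin S}\frac{|v|^{-1}+\frac12(L_v^++L_v^-)}{1+|v|^{-1}}.
\]
Write $L_U(z,\cdot)$ for the $L$-function on $U$ in the variable $z=q^{-s}$. Then $Z(\rho;y)$ equals
\[
\prod_aL_U(y_a^2/q,\Sym^2\rho_a)\prod_{a<a'}L_U(y_ay_{a'}/q,\rho_a\otimes\rho_{a'})
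\]
times an Euler product which converges absolutely for $|y_a|<q^{1/4}$. Hence it is meromorphic there. For $J\subset\{1,\dots,r\}$, let $(\rho^J;y^J)$ be obtained by replacing $(\rho_a,y_a)$ with $(\rho_a^\vee,y_a^{-1})$ for $a\in J$.

\subsection{Main results}
Let $\mc D$ be the set of $y$ with all $|y_a|\le1$ and $\prod_a|y_a|^{2d_a}\ge\frac12$. It contains the torus on which every $s_a$ lies on the critical line.

\begin{thm}\label{main}
Let $\rho_1,\dots,\rho_r$ be admissible. There is a constant $B\ge1$, depending only on $U$ and the $\rho_a$ over $\overline\bF_2$, with the following property. If $\theta:=Bq^{-1/4}\le\frac14$, then as $m\to\infty$ we have, uniformly for $y\in\mc D$,
\[
\frac1{\#\mc X_m}\sum_{\chi\in\mc X_m}\prod_{a=1}^r\Lambda(y_a,\rho_a\otimes\chi)
=\sum_{J}Z(\rho^J;y^J)\prod_{a\in J}\varepsilon_ay_a^{N_a(m)}+O(\theta^m).
\]
The singularities of the sum over $J$ are removable on $\mc D$. The implied constant depends on $q$, $S$ and $\rho$.
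\end{thm}

Thus the theorem applies to any given $\rho$ over every sufficiently large extension of the constant field. Ramified local conditions can be imposed by absorbing a fixed quadratic character into the $\rho_a$.

\begin{cor}\label{ell}
Let $\mc E$ be a non-isotrivial elliptic curve over $\bF_{q_0}(T)$, with $q_0$ even, and let $r\ge1$. Let $q$ be a power of $q_0$, sufficiently large in terms of $\mc E$ and $r$. Let $S$ be the set of bad places, and suppose that $\eta$ gives root number $1$. Then
\[
\frac1{\#\mc X_m}\sum_{\chi\in\mc X_m}L(1,\mc E^\chi)^r=P_r(m)+O(\theta^m),
\]
where $P_r$ is a polynomial of degree $r(r-1)/2$ with leading coefficient
\[
2^{r^2}\prod_{j=1}^{r-1}\frac{j!}{(2j)!}\cdot\lim_{y\to(1,\dots,1)}Z(\rho;y)\prod_{a<a'}(1-y_ay_{a'}).
\]
\end{cor}

\begin{cor}\label{nonv}
In Theorem \ref{main}, suppose that the $\rho_a$ are symplectically self-dual and pairwise geometrically non-isomorphic, and that all $\varepsilon_a=1$. Then the mean value of $\prod_a\Lambda(1,\rho_a\otimes\chi)$ tends to $2^rZ(\rho;1,\dots,1)\ne0$. In particular, if the $\rho_a$ are the normalized first cohomology groups of abelian varieties, then for infinitely many $\chi$ all $r$ twists have rank zero.
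\end{cor}

Let $\mc I_{g+1}$, $\mc F_{g+1}$ and $\mc F'_{g+1}$ be the families of \cite{BJ}. They parametrize the quadratic fields of genus $g$ in which $\infty$ ramifies, splits or is inert.

\begin{cor}\label{dir}
Let $q$ be sufficiently large in terms of $r$. Over each of these families, the mean value of $L(\frac12,\chi_u)^r$ equals the polynomial in $g$ of degree $r(r+1)/2$ given by the recipe, up to $O(\theta^g)$. In particular, \cite[Conjecture 3.1]{Ma} holds for such $q$.
\end{cor}

\section{Preliminaries}
\subsection{Results from the literature}
All cohomology is geometric. We sometimes work over a field $\kappa=\bF_q(b_1,\dots,b_t)$ of rational functions. Our objects over $\kappa$ spread out over dense open subsets of $\Aff^t$, and weights refer to these models. We use the following facts.

\begin{enumerate}
\item[(T1)] \cite[\S\S4.1, 5.1, 5.3]{BBD} Direct image under an affine open immersion preserves perversity and lower bounds for weights. Mixed perverse sheaves have a weight filtration, compatible with external products and smooth pullback. Restriction to the zero locus of $h$ functions maps ${}^pD^{\ge0}$ into ${}^pD^{\ge-h}$. On an affine variety, $H_c^j(K)=0$ for $j<0$ and $K\in{}^pD^{\ge0}$.
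\item[(T2)] \cite{Sp} If $\Gm$ acts linearly with positive weights on an affine space and $K$ is equivariant, then $R\Gamma(K)$ equals the stalk $K_0$. Hence, if $K$ is pure of weight $w$, then $H^j(K_0)$ is pure of weight $j+w$.
\item[(T3)] \cite[Theorem 12]{Ka2} If $V\subset\Aff^N$ is defined by $h$ equations, and these and $\varphi$ have degree at most $\delta$, then $\dim H_c^*(V,\mc L(\varphi))\le3(\delta+2)^{N+h}$.
\item[(T4)] \cite[3.4.1]{Ka1}, \cite[Lemma 3.3]{Be} Let $V\subset\Aff^N$ be closed, smooth and equidimensional, and let $\mc G$ be lisse with $\ell$-adic or mod $\ell$ coefficients. For a general hyperplane $H$, we have $H^j(V,V\cap H;\mc G)=0$ unless $j=\dim V$.
\end{enumerate}

\subsection{The family and its Betti numbers}
Let $\Sigma\supset S$ be a reduced divisor on $\PP^1_\kappa$, obtained by adding rational points to $S$, and let $0\le D\le\Sigma$. Consider pairs $(M,f)$ of binary forms of degrees $m\ge1$ and $2m$, modulo $(M,f)\sim(\lambda M,\lambda^2f)$. Let $\BB_m(\Sigma)$ be the variety of those for which $M$ has no zero on $\Sigma$ and the curve $X^2+MX=f$ is smooth. It is smooth of dimension $3m+1$.

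Put $u=f/M^2$. The curve is smooth when $M$ is prime to $f'^2+fM'^2$ in each affine chart, that is, when $\chi_u$ has conductor exactly $2\operatorname{div}M$. Over $\bF_q$, each character arises from $q^{m+1}/2$ points.

Let $\mc V_a$ be the sheaf on $\BB_m(\Sigma)$ with stalks $H^1_c(\PP^1-\Sigma-\operatorname{div}M,\rho_a\otimes\mc L(u))$. The other cohomology groups vanish. This sheaf is the anti-invariant part of the cohomology of a smooth double cover which is \'etale above $\Sigma$. Hence it is lisse, of rank $O(m)$. The same holds with mod $\ell$ coefficients. For $n=(n_1,\dots,n_r)$ put $|n|=\sum n_a$ and
\[
\mc G_{n,D}=\mc L(\tr_Du)\otimes\bigotimes_a{\textstyle\bigwedge^{n_a}}\mc V_a,\qquad
H_i(m,n;\Sigma,D)=H_c^{6m+2-i}(\BB_m(\Sigma),\mc G_{n,D}).
\]

Let $b\in\Sigma$ be a rational point outside $D$, and choose a coordinate $x$ with $x(b)=\infty$. Then $\BB_m(\Sigma)=\Aff^1\times B_m(\Sigma)$, where the first coordinate is $u(b)$ and $B_m(\Sigma)$ consists of the pairs with $M$ monic of degree $m$ and $\deg f<2m$. Adding a constant $\lambda$ to $u$ twists $\mc G_{n,D}$ by $\mc L(\lambda)^{|n|+\deg D}$. Hence, up to a Tate twist,
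\begin{equation}\label{parity}
H_c^{6m-i}(B_m(\Sigma),\mc G_{n,D})=H_i(m,n;\Sigma,D)\oplus H_i(m,n;\Sigma,D+b),
\end{equation}
where one summand vanishes by parity.

\begin{lem}\label{betti}
There is $B_0\ge1$, depending only on $U$ and the $\rho_a$ over $\overline\bF_2$, such that $\sum_i\dim H_i(m,n;S,D)\le B_0^m$ for all $m$, $n$ and $D\le S$.
\end{lem}
\begin{proof}
We work over $\overline\bF_2$, and may assume that $|n|=O(m)$. Call a variety \emph{small} if it is cut out in $\Aff^{O(m)}$ by $O(m)$ equations of bounded degree. Multiplication of polynomials is bilinear in the coefficients. A congruence can be expressed by adjoining the quotient as an unknown, and coprimality by adjoining the reduced B\'ezout coefficients. So the strata of $\BB_m(S)$ on which $M$ has a given degree in $T$ are small. They are smooth, and there are at most $m+1$ of them.

Let $V=V_0\supset V_1\supset\cdots$ be a stratum and its successive general hyperplane sections. Put $c(\mc G)=\sum_h\dim H^*(V_h,V_{h+1};\mc G^\vee)$. By duality, $\dim H^*_c(V,\mc G)\le c(\mc G)$. By (T4), each summand is an Euler characteristic up to a fixed sign. So $c(\mc G)$ is the sum of the non-negative numbers $c(\cdot)$ over the Jordan--H\"older factors of $\mc G$ mod $\ell$.

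Choose a finite \'etale cover $U'\to U$, possibly disconnected, whose permutation representation mod $\ell$ contains the Jordan--H\"older factors of each $\rho_a$ mod $\ell$ with their multiplicities. Replacing the $\rho_a$ by this representation can only increase $c(\mc G_{n,D})$. It is therefore enough to bound the Betti numbers of $\mc L(\tr_Du+\sum_a\tr_{D_a}u)$ on the variety of tuples $(u,D_1,\dots,D_r)$. Here $u\in V_h$, and $D_a$ is an effective divisor of degree $n_a$ on $U'$ avoiding the poles of $u$.

Away from $\infty$, the divisor $D_a$ is an ideal in a fixed finite free $\overline\bF_2[T]$-algebra. Describe it by its Hermite normal form $H_a$. Stratify by the degrees of the diagonal entries and by the parts of the $D_a$ above $\infty$. This gives $O(m^{O(1)})$ strata.

The ideal condition reads $H_aA=A'H_a$, for finitely many fixed matrices $A$ and unknown matrices $A'$ of degree $O(m)$. With $F=\det H_a$, avoiding $S$ and the poles is a coprimality condition on $F$. The finite part of $\tr_{D_a}u$ is the coefficient of $T^{\deg F-1}$ in $F'f/M^2$ mod $F$. So each stratum is small and the phase has bounded degree. Now apply (T3).
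\end{proof}

\subsection{An algebra of stalks}\label{algebra}
Fix $\Sigma$, a rational point $b\in\Sigma-S$, a divisor $D\le\Sigma-b$, and the coordinate $x$. Put $\Sigma_0=\Sigma-b\subset\Aff^1$. Let $E_a$ be the stalk of $\rho_a$ at $b$, let $E=\bigoplus E_a$, and let $d=\dim E$.

A \emph{coloured set} is a finite set $I$ consisting of $m$ \emph{poles}, $n_a$ \emph{points} of each colour $a$, and at most one \emph{mark} $*$. Let $Y_I$ be the affine space with the following coordinates: $z_e$ for $e\in I$, the coefficients of a polynomial $f(x)$ of degree less than $2m$, and one more coordinate $\tau$ if $I$ is marked. Put $M=\prod_{e\text{ pole}}(x-z_e)$ and $u=f/M^2$.

Let $\jmath:U_I\to Y_I$ be the open set where $X^2+MX=f$ is smooth and $M(z_e)\ne0$ for all points $e$. If $I$ is marked, we also require $\tau\ne0$ and $z_e\notin z_*+\tau\Sigma_0$ for $e\ne*$. This is the complement of a hypersurface. For unmarked $I$ put
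\[
L_I=\mc L\Big(\sum_{e\text{ point}}u(z_e)\Big)\otimes\bigotimes_{e\text{ point}}E_{a(e)}^\vee.
\]
For marked $I$, replace $E_{a(e)}^\vee$ by the pullback of $\rho_{a(e)}^\vee$ under $(z_e-z_*)/\tau$, and add to the phase the trace of $u$ over $z_*+\tau D$.

Let $K_I=R\jmath_*L_I$. It is perverse up to shift, and its weight filtration has graded pieces $K_I^w$, pure of weight $w\ge0$. All these objects are equivariant under translation and scaling of $x$, and scaling has positive weights on $Y_I$. Let $F_I$ be the restriction of $K_I$ to the \emph{zero section} $\Aff^I=\{f=0,\ \tau=0\}$. By (T1), $F_I[|I|]\in{}^pD^{\ge0}$. Applying (T1) to the quotient by translations gives
\begin{equation}\label{artin}
H_c^j(\Aff^I,F_I)=0\qquad\text{for }j\le|I|,\quad I\ne\emptyset.
\end{equation}

Let $\mc H_I=\bigoplus_{j,w}\mc H^j(K_I^w|_{\Aff^I})$ be the first page of the weight spectral sequence. It is a complex of sheaves whose differential sends $(j,w)$ to $(j+1,w-1)$. So it is a sum of subcomplexes $\mc H_I^\nu$, with $\nu=j+w$. By d\'ecalage \cite[1.3]{De1}, $F_I$ has a finite increasing filtration with graded pieces $\mc H_I^\nu$. Let $R_I$ be the dual of the stalk of $\mc H_I$ at the origin. It is a chain complex graded by the \emph{degree} $j$ and the \emph{weight} $\nu\ge j$.

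A \emph{twisted commutative dg algebra} is a functor $I\mapsto P_I$ from coloured sets and bijections to complexes, with $P_\emptyset=\Ql$ and with associative, graded commutative products $P_{I_1}\otimes P_{I_2}\to P_{I_1\sqcup I_2}$. A partition $\pi$ of $I$ defines a diagonal $\Delta_\pi\subset\Aff^I$ of dimension $|\pi|$, and these diagonals stratify $\Aff^I$. Put $P_\pi=\bigotimes_{\beta\in\pi}P_\beta$. Let $\mathrm{Sh}_I(P)$ be the complex of sheaves which is constant with value $P_\pi^\vee$ on the open stratum of $\Delta_\pi$, and whose generization maps are dual to the products.

\begin{prop}\label{fact}
The $R_I$ form a twisted commutative dg algebra, and $\mc H_I=\mathrm{Sh}_I(R)$. The stalks of $\mc H_I^\nu$ are pure of weight $\nu$. The homology of $R_I$ is the dual of $\operatorname{gr}^WH^*(U_I,L_I)$.
\end{prop}
\begin{proof}
Let $I=I_1\sqcup I_2$ with $I_2$ unmarked. Restrict to the open set where no pole of one part meets an element of the other. If there is a mark, require also that $I_2$ avoids $z_*$ and $z_*+\tau\Sigma_0$. On this set, the partial fraction decomposition $u=u_1+u_2$ identifies $Y_I$ with $Y_{I_1}\times Y_{I_2}$ and $U_I$ with $U_{I_1}\times U_{I_2}$.

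The sheaf $L_I$ differs from $L_{I_1}\boxtimes L_{I_2}$ in two ways. First, the phase contains cross terms such as $u_2(z_e)$ for $e\in I_1$. These are regular on the whole open set and vanish on the zero section. Second, in the marked case, for a point $e\in I_2$ the space $E_{a(e)}^\vee$ is replaced by the pullback of $\rho_{a(e)}^\vee$ under $(z_e-z_*:\tau)$. This pullback is lisse of weight $0$ on the whole open set, and equals $E_{a(e)}^\vee$ where $\tau=0$.

Twisting by such lisse sheaves commutes with $R\jmath_*$ and preserves the weight filtration. Hence, on this open part of the zero section,
\begin{equation}\label{box}
F_I\simeq F_{I_1}\boxtimes F_{I_2},\qquad\mc H_I\simeq\mc H_{I_1}\boxtimes\mc H_{I_2}.
\end{equation}
These isomorphisms are induced by the canonical isomorphisms $\mc L(\varphi+\varphi')\simeq\mc L(\varphi)\otimes\mc L(\varphi')$. So they are associative and symmetric.

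By translation invariance $\mc H_I$ is constant on the small diagonal. By \eqref{box} it is then constant on every stratum, with value $R_\pi^\vee$. The closure of each stratum is smooth, so the direct image of a constant sheaf on a stratum is constant on its closure. Thus a sheaf which is constant on the strata is determined by its values and its generization maps. The duals of the generization maps from the origin to the strata with two blocks define the products. Their associativity and commutativity, and the equality $\mc H_I=\mathrm{Sh}_I(R)$, follow from \eqref{box}.

Purity holds at the origin by (T2), and elsewhere by \eqref{box}. So the weight spectral sequence of the stalk at the origin degenerates at the second page. By (T2) its abutment is $H^*(U_I,L_I)$.
\end{proof}

Choose a minimal model $P\to R$. This is a weight-preserving quasi-isomorphism from a free algebra $P_I=\bigoplus_\pi G_\pi$ whose differential maps generators to decomposable elements. It is constructed by induction on $|I|$, taking for $G_I$ the homology of the cone of $\bigoplus_{|\pi|\ge2}G_\pi\to R_I$.

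\begin{prop}\label{gen}
The space $G_I$ lies in degrees $j\ge|I|-1$.
\end{prop}
\begin{proof}
Only subsets of $I$ are involved, so after specialization we may assume that $\kappa$ is finite. The complex $\mc H_I$ is quasi-isomorphic to $\mathrm{Sh}_I(P)$. As a graded sheaf, the latter is the sum of the constant sheaves $G_\pi^\vee$ on the closed diagonals $\Delta_\pi$. We claim that
\begin{equation}\label{Hc}
H_c^*(\Aff^I,\mc H_I)=\bigoplus_\pi G_\pi^\vee[-2|\pi|](-|\pi|).
\end{equation}
The right side is the first page of the hypercohomology spectral sequence. The first differential preserves $|\pi|$, so it vanishes by minimality. The later ones change $|\pi|$. They vanish because they commute with the standard Frobenius of the constant sheaves. This proves \eqref{Hc}.

On $\mc H_I^\nu$, the actual Frobenius is the standard one times a commuting automorphism of weight $\nu$. So the $(\nu,\pi)$ term of \eqref{Hc} has Frobenius weight $\nu+2|\pi|$.

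The filtration of $F_I$ gives a spectral sequence from \eqref{Hc} to $H_c^*(\Aff^I,F_I)$. Its differentials lower $\nu$ and preserve Frobenius weights, so they raise $|\pi|$. A non-zero element of $G_I^\vee$ of degree $j$ lies in total degree $j+2$ and has $|\pi|=1$, so it is not hit. If it survives, then $j+2\ge|I|+1$ by \eqref{artin}. Otherwise it maps to a term with $|\pi|\ge2$. Induction on $|I|$ then gives
\[
j+3\ge(|I|-|\pi|)+2|\pi|\ge|I|+2.\qedhere
\]
\end{proof}

Let $\sR$ be the sum of the coinvariants $(R_I)_{\operatorname{Aut}I}$ over isomorphism classes of coloured sets. It is graded by $(m,n)$. Its unmarked part is a commutative dg algebra, and its marked part $\sR^*$ is a dg module over it. We call $i=j-|n|$ the \emph{reduced degree} and $\nu-|n|$ the \emph{reduced weight}. From now on homology is indexed by $i$, and a further subscript refers to $m$.

For $m\ge1$, Poincar\'e duality and the K\"unneth formula give
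\begin{equation}\label{hom}
H_i(\sR^*)_{m,n}=\operatorname{gr}^WH_c^{6m+2-i}\big(\Gm\times B_m(\Sigma),\mc G_{n,D}\big)(3m+1+|n|).
\end{equation}
The unmarked part has a similar description. In particular, for each $m\ge1$ the homology of $\sR_m$ is finite dimensional and vanishes for $i<0$.

The unmarked part with $m=0$ is $\Sym E$, in degree $j=0$. Form the Koszul complex $\sR\otimes\bigwedge E$ on $E$. The new generators have $j=1$, $|n|=1$ and $\nu=0$. Let $\sC$ be its unmarked part, and let $\sN$ be its marked part with $m\ge1$. In both,
\begin{equation}\label{wt}
\text{reduced weight}\ \ge\ i-d.
\end{equation}
Let $\mc P$ be the polynomial ring on the part of $H_0(\sC)_1$ with $|n|$ even. It acts on each $H_i(\sN)$. For a list $\mathbf s$ of homogeneous elements of $\mc P_1$, let $\sN/\mathbf s$ denote the Koszul complex of $\sN$ on cycles representing them.

\begin{cor}\label{fg}
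Let $\mathbf s$ be a homogeneous basis of $\mc P_1$. There is $c_1$, depending only on $d$, such that $H_i(\sN/\mathbf s)_m=0$ for $m>2i+c_1$. Each $H_i(\sN)$ is a finitely generated $\mc P$-module.
\end{cor}
\begin{proof}
The unmarked generators of the minimal model with $m=0$ are the elements of $E$. So the Koszul complex on $E$ is quasi-isomorphic to the free algebra on the remaining generators. Among these, the unmarked ones with $(m,i)=(1,0)$ form a basis of $H_0(\sC)_1$. By Proposition \ref{gen}, the other unmarked ones have $i\ge\max(1,m-1)\ge m/2$, and the marked ones have $i\ge m$.

Taking the Koszul complex on $\mathbf s$ removes the even generators with $(m,i)=(1,0)$. Each odd one occurs at most once in a monomial. Omitting the marked part with $m=0$ affects only $m\le\dim\mc P_1$, where there is no homology with $i<0$. This proves the first claim.

It follows that each $H_i(\sN/\mathbf s)$ is finite dimensional. For any dg module $\mathsf M$, the quotient $H_i(\mathsf M)/sH_i(\mathsf M)$ embeds in $H_i(\mathsf M/s)$. The second claim follows from the graded Nakayama lemma, one variable at a time.
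\end{proof}

\subsection{The algebra in degree zero}
Let $W=\bigwedge(\Ql^2\otimes E^\vee)^{\mathrm{SL}_2}$. By skew Howe duality \cite[\S3.8]{How}, this is the irreducible representation of $\mathrm{Sp}(E\oplus E^\vee)$ of highest weight $(1,\dots,1)$. The vector $1$ is extremal, and the nilradical $\Sym^2E^\vee$ acts by multiplication by the quadratic invariants. The closed orbit in $\PP(W)$ is the Lagrangian Grassmannian. By Kostant's theorem \cite{Lic}, a non-zero $p\in W$ lies over this orbit if $p\otimes p$ lies in the subrepresentation generated by $1\otimes1$.

\begin{prop}\label{LG}
The reduced weights of $H_0(\sC)_1$ are at most $0$. The part of reduced weight $0$ is $W^\vee$, with a Tate twist by $|n|/2$ in multidegree $n$. If $0\ne p\in W$ is homogeneous and $p\otimes p$ factors through the product $W^\vee\otimes W^\vee\to H_0(\sC)_2$, then $p$ defines a point of the Lagrangian Grassmannian.
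\end{prop}
\begin{proof}
The colours only contribute tensor factors $E_a^\vee$, which we omit until the last step. Let $I$ consist of $m\in\{1,2\}$ poles and $n$ points. Let $Y$ be the space of the pole coordinates and $f$, with $M(1)\ne0$. Let $C\to Y$ be the projective curve $X^2+MX=f$, and let $\jmath:Y^\circ\to Y$ be the locus where it is smooth.

Write $1_\pm$ and $\infty_\pm$ for the points of $C$ above $x=1$ and $x=\infty$. Let $\widetilde V$ be the anti-invariant part of $H^1(C-\infty_\pm,1_\pm)$. It is lisse of rank $2m$ on $Y^\circ$. Its weight-graded pieces are a line $\delta$ of weight $0$, the sheaf $V=H^1(C)$, and $\Ql(-1)$. Let $\mc A_m\subset\bigoplus_n\widetilde V^{\otimes n}$ be the algebra of invariants of the geometric local monodromy group at the origin of $Y$.

\emph{Step 1: $\mc A_m$ is dual to $H_0$.} For a point $e$, the complex $K_I$ is independent of $z_e$ near $1$ and $\infty$, up to a lisse twist. So its direct image to $Y$, relative to the divisors $z_e=1$, commutes with base change. This direct image is $R\jmath_*\widetilde V^{\otimes n}[-n]$. Hence the part of $\mc A_m$ of degree $n$ is $H^n((\Aff^1,1)^n,F_I|_0)$, where $|_0$ denotes the fibre over the origin. The cohomology of a product of pairs is that of the total complex of the evident cube.

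For a set $J$ of points, let $O_J\subset\Aff^I$ be the open set where the points in $J$ avoid the poles. By \eqref{box}, $\Gamma(O_J,\mc H_I)=R_{I-J}^\vee$. The total complex of the cube
\begin{equation}\label{cube}
J\longmapsto\Gamma(O_J,\mc H_I)
\end{equation}
is dual to $\sC_I$, the Koszul complex before taking coinvariants. By (T2) it computes $R\Gamma((\Aff^1,1)^n,\mc H_I|_0)$. The summand of index $\nu$ is pure of weight $\nu$. So the spectral sequence of the filtration of $F_I$ degenerates and induces the weight filtration, which Frobenius splits. Thus $H_0(\sC_I)^\vee$ is the part of $\mc A_m$ of degree $n$.

\emph{Step 2: the product.} Let $m=2$, and let $z=(z',z'')$ be a geometric generic point of the zero section of $Y$. Let $A'$ and $A''$ be the strict henselizations of the $x$-line at $z'$ and $z''$. Let $\xi$ be a geometric generic point of this line, lifted to $A'$, to $A''$ and to the strict henselization at $1$. On these schemes, cohomology is taken with finite coefficients before passing to the limit.

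Let $F$ be a complex on $\Aff^n$ whose cohomology sheaves are constant on the strata defined by the equations $z_e=z'$ and $z_e=z''$. Restriction of pairs gives isomorphisms
\[
R\Gamma((\Aff^1,1)^n,F)\simeq R\Gamma((\Aff^1,\xi)^n,F)\simeq\bigoplus_JR\Gamma\big((A',\xi)^J\times(A'',\xi)^{J^c},F\big),
\]
the first by way of the henselization at $1$. Indeed, d\'evissage and the K\"unneth formula reduce this to $n=1$ and a constant or skyscraper sheaf, where it is clear. The same holds with one pole in place of two.

Compose generization from $0$ to $z$, these isomorphisms for $F_I|_z$, and \eqref{box}. In the lowest degree we obtain a map
\[
\Delta:\mc A_2\to\mc A_1\otimes\mc A_1,
\]
where the tensor product sums over the ways of dividing the points between the two poles. Every map used commutes with the cup products that combine two disjoint sets of points. So $\Delta$ is multiplicative.

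Every map used is also functorial in the filtered complex $F_I$, so $\Delta$ respects the weight filtrations. The cube \eqref{cube} restricts compatibly to all the cubes above, and taking germs of its sections is dual to multiplication in $R$. Hence $\operatorname{gr}^W\Delta$ is dual to the product of $H_0(\sC)$.

\emph{Step 3: monodromy.} For $m=1$, the curve is a conic. The extension class of $\widetilde V$ is the Kummer class of the cross-ratio of $\infty_\pm$ and $1_\pm$. This has a zero or a pole where the conic splits into two lines. So the local monodromy is unipotent and non-trivial. The Frobenius eigenvalues on $\widetilde V$ are $1$ and $q$. Therefore $\mc A_1$ has reduced weights at most $0$, and its part of reduced weight $0$ consists of the $\mathrm{SL}_2$-invariants. These are generated by an alternating tensor $\omega$ of degree $2$.

Let $m=2$. The sheaf $H^1(C-\infty_\pm)$ is defined without the condition $M(1)\ne0$ and is equivariant under scaling. Applying (T2) to its finite level covers shows that its local and global monodromy groups agree. Every curve of genus one with two distinct marked points occurs in the family. So $V$ has monodromy $\mathrm{SL}_2$, and $\infty_+-\infty_-$ is not torsion. By the Lang--N\'eron theorem its Kummer class is non-zero. Hence $H^1(C-\infty_\pm)$ has monodromy group $\mathrm{SL}_2\ltimes V$.

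The fibre at the origin is $X(X+x^2)=0$. Choose the signs so that $1_+$ and $\infty_+$ lie on the same component. Then $1_\pm-\infty_\pm$ has degree zero on each component. By proper base change, it is $\ell$-divisible in the Picard group over the strict henselization of $Y$. So $1_+-1_-$ and $\infty_+-\infty_-$ have the same Kummer class.

A Frobenius lift normalizes the local monodromy group. After correcting it by an element of that group, we may assume that it is scalar on $V$. It then grades the Lie algebra by weights. By the last two paragraphs, the part of weight $0$ is $\mathfrak{sl}_2$, and the part of weight $-1$ is the graph of an isomorphism $\operatorname{Hom}(\Ql(-1),V)\simeq\operatorname{Hom}(V,\delta)$. Its commutators fill the line of weight $-2$.

Thus the group is the stabilizer of a non-zero vector of $\delta$ in $\mathrm{Sp}(\widetilde V,\widetilde\omega)$, for a symplectic tensor $\widetilde\omega$ of reduced weight $0$. An invariant of reduced weight $0$ is fixed by a parabolic subgroup, hence by $\mathrm{Sp}_4$. By the first fundamental theorem, such invariants are generated by $\widetilde\omega$, up to permutation of the factors.

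\emph{Step 4.} Restore the colours. Since $\widetilde V$ lies in odd degree, we obtain invariants in $\bigwedge(\widetilde V\otimes E^\vee)$. This proves the first two claims.

The reduced weights of $\mc A_1\otimes\mc A_1$ are at most $0$, so projection to reduced weight $0$ is multiplicative. It sends $\Delta(\widetilde\omega)$ to $\alpha\,\omega\otimes1+\beta\,1\otimes\omega$ for some scalars $\alpha,\beta$. So $p\otimes p$ lies in the subalgebra of $W\otimes W$ generated by the elements $\alpha\,g\otimes1+\beta\,1\otimes g$, with $g\in\Sym^2E^\vee$. If $\alpha\beta=0$, then $p$ is a scalar. Otherwise, as $p$ is homogeneous, we may rescale so that $\alpha=\beta=1$. Kostant's theorem then applies.
\end{proof}

\section{Proof of Theorem \ref{main}}
We put
\[
A_m(y)=q^{-2m}\sum_{\chi\in\mc X_m}\prod_a\Lambda(y_a,\rho_a\otimes\chi),
\]
\[
y_J=\prod_{a\in J}y_a^{2d_a},\qquad Q(z;y)=\prod_J(1-y_Jz).
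\]
In \S\ref{squares} we find the limit of each coefficient of $A_m$. In \S\ref{error} we show that $A_m$ nearly satisfies the recurrence defined by $Q$. The two are combined in \S\ref{end}.

\subsection{The Main Term: Contribution of squares}\label{squares}
\begin{lem}\label{limit}
There is $c_0>0$ such that $\#\mc X_m=c_0q^{2m}+O(q^m)$, and $A_m(y)\to c_0Z(\rho;y)$ coefficientwise as $m\to\infty$.
\end{lem}
\begin{proof}
Let $\Sigma$ be a finite set of places and $0\le D\le\Sigma$. If $M$ is prime to $\Sigma$ and $2\deg M\ge\deg\Sigma$, then $H^0(\mc O(2M))$ maps onto the functions on $\Sigma$. So for $D\ne0$, the sum of $\chi(D)$ over the characters of conductor at most $2M$ vanishes. By M\"obius inversion, the sum of $\chi(D)$ over the characters unramified on $\Sigma$ with conductor of degree $2m$ is $O(q^m)$.

For $D=0$ this sum is the coefficient of $z^m$ in
\[
2\,\frac{1-z}{1-q^2z}\prod_{v\in\Sigma}\frac{1-(qz)^{\deg v}}{1-z^{\deg v}},
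\]
which is $2(1-q^{-2})q^{2m}\prod_{v\in\Sigma}(1+|v|^{-1})^{-1}+O(q^m)$. Thus the local behaviours at distinct places are asymptotically independent. A place $v\notin S$ ramifies with probability $1/(|v|+1)$, and otherwise $\chi(v)=\pm1$ with equal probability. Each coefficient of $A_m$ involves only finitely many places, so the lemma follows.
\end{proof}

\subsection{The Error Term: A recurrence in the genus}\label{error}
Let $b_1,b_2,\dots$ be independent variables over $\bF_q$. We apply \S\ref{algebra} with $\Sigma=S\cup\{b_1,\dots,b_t\}$ and $b=b_1$.

For $J\subset\{1,\dots,r\}$, the part of $W^\vee$ with $n_a=2d_a$ for $a\in J$ and $n_a=0$ otherwise is a line. Let $\sigma_J\in\mc P_1$ span it, and let $\sigma$ be the list of all $\sigma_J$. Since $(\det\rho_a)^2=1$, the Galois group of $\kappa$ acts on this line as on $\Ql(\sum_{a\in J}d_a)$.

\begin{lem}\label{supp}
The $\sigma_J$ have no common zero other than the origin on the support of the $\mc P$-module $H_i(\sN)$.
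\end{lem}
\begin{proof}
Let $\Omega$ be an algebraic closure of $\bF_q(b_2,b_3,\dots)$, and let $\Gamma$ be the absolute Galois group of $\Omega(b_1)$. Call a $\Gamma$-module \emph{bounded} if it has only finitely many isomorphism classes of irreducible constituents.

Let $\Sigma'$ be obtained from $\Sigma$ by adding a non-empty finite set of points $b_l$ with $l>t$, and let $D'\le\Sigma'$. We claim that $\bigoplus_{m,n}H_i(m,n;\Sigma',D')$ is bounded for every $i$. Carry out the construction of \S\ref{algebra} at one of the new points $b_l$. There $\Gamma$ acts trivially on $E$ and $\mc P$. So the modules $H_i(\sN)$ of that construction are bounded, by Corollary \ref{fg}.

If $\mathsf M'$ is the Koszul complex of a module $\mathsf M$ on one element of $E$, there is an exact sequence
\[
H_i(\mathsf M')\to H_i(\mathsf M)\to H_{i-1}(\mathsf M),
\]
the last map being multiplication by that element. For $m\ge1$ our modules have no homology with $i<0$. By induction on $i$, boundedness passes from $\mathsf M'$ to $\mathsf M$. Removing the variables one at a time and using \eqref{hom} and \eqref{parity}, we obtain the claim.

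On $\BB_m(\Sigma')$, the sheaf $\mc V_a$ for $\Sigma$ is the quotient of the one for $\Sigma'$ by $\bigoplus_l\rho_{a,b_l}\otimes\mc L(u(b_l))$. By the Koszul resolution of an exterior power of a quotient, the claim remains true for the sheaves $\mc G_{n,D}$ defined using $\Sigma$.

The open sets $\BB_m(\Sigma\cup b_l)$, for $t<l\le t+i+1$, cover $\BB_m(\Sigma)$ outside a closed set of codimension greater than $i$. So $H_c^{6m+2-i}$ of their union maps onto $H_i(m,n;\Sigma,D)$. By the Mayer--Vietoris spectral sequence, $\bigoplus_{m,n}H_i(m,n;\Sigma,D)$ is bounded for all $i$ and $D\le\Sigma$. Returning to the construction at $b_1$, we conclude from \eqref{parity} and \eqref{hom} that $H_i(\sN)$ is bounded.

Now $\Gamma$ acts on $\mc P$ through $E$. Its image in $\mathrm{GL}(E)$ is Zariski dense in the geometric monodromy group $\mathsf G$ of $\bigoplus\rho_a$, which is reductive. Let $\Xi$ be the support of $H_i(\sN)$, and let $H$ be a finite dimensional $\Gamma$-stable space of generators. The reduced coordinate ring of $\Xi$ is a subquotient of $\operatorname{Hom}(H,H_i(\sN))$, so it is bounded.

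Hence a maximal torus of $\mathsf G^\circ$ has only finitely many weights on this ring. The powers of a weight vector are non-zero, so all these weights are trivial. Thus $\mathsf G^\circ$ fixes $\Xi$ pointwise.

Suppose that the $\sigma_J$ have a non-zero common zero $p\in\Xi$. By Borel's fixed point theorem, we may take $p$ homogeneous for $n$ and for the weight. Since $\mc P$ acts through $H_0(\sC)$, the point $p$ defines a homomorphism on the image of $\mc P$ in $H_0(\sC)$. By \eqref{wt}, elements of negative reduced weight are nilpotent there. So $p\in W$.

By Proposition \ref{LG}, $p$ defines a Lagrangian in $E\oplus E^\vee$. By homogeneity this Lagrangian is $\bigoplus_a(E'_a\oplus E_a'^\perp)$ for subspaces $E'_a\subset E_a$. These are stable under $\mathsf G^\circ$, so Lie-irreducibility gives $E'_a=0$ or $E'_a=E_a$. Hence $p$ is dual to some $\sigma_J$, a contradiction.
\end{proof}

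\begin{prop}\label{van}
There is $c_2$, depending only on $r$ and $d$, such that the part of $(\sN/\sigma)_m$ of reduced weight less than $m/2-2c_2$ is acyclic.
\end{prop}
\begin{proof}
By Corollary \ref{fg} and Lemma \ref{supp}, each $H_i(\sN/\sigma)$ has finite length. Suppose that $s\in\mc P_1$ acts nilpotently on $H_i(\mathsf M)$ and $H_i(\mathsf M)_m\ne0$. Multiplying by a power of $s$ gives a non-zero class killed by $s$. So $H_{i+1}(\mathsf M/s)_{m'}\ne0$ for some $m'>m$.

Apply this in turn to a basis $\mathbf s$ of $\mc P_1$, of cardinality $h$. If $H_i(\sN/\sigma)_m\ne0$, then $H_{i+h}((\sN/\mathbf s)/\sigma)_{m'}\ne0$ for some $m'\ge m$. The Koszul generator attached to $\sigma_J$ has $(m,i)=(1,1)$, so Corollary \ref{fg} gives $m\le2(i+h)+c_1$. This generator has reduced weight $0$. So by \eqref{wt}, an element of $\sN/\sigma$ of reduced degree $i$ has reduced weight at least $i-d-2^r$. The proposition follows.
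\end{proof}

It is essential that $c_2$ does not depend on $\Sigma$. We now put $B=4B_0$, with $B_0$ as in Lemma \ref{betti}.

\begin{prop}\label{rec}
Write $Q(z;y)\sum_{m\ge1}A_m(y)z^m=\sum_mh_m(y)z^m$. Then $h_m(y)\ll(\theta/2)^m$ when all $|y_a|\le1$.
\end{prop}
\begin{proof}
By the maximum principle we may assume that all $|y_a|=1$. Let $\Lambda^\Sigma$ denote $\Lambda$ with the Euler factors at $\Sigma$ removed. The Euler factors at $S$ are fixed bounded functions, and the signs $\eta$ can be detected by the values $\chi(D)$ for $D\le S$. So we may replace $A_m$ by the case $q'=q$ of
\[
q'^{-2m}\sum_\chi\chi(D)\prod_a\Lambda^S(y_a,\rho_a\otimes\chi).
\]
Here $q'=q^e$, and $\chi$ runs over all quadratic characters of $\bF_{q'}(T)$ unramified at $S$ with conductor of degree $2m$. Let $h_m(y;q')$ be the resulting coefficient. We first show that for fixed $m$,
\begin{equation}\label{largeq}
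h_m(y;q')=O_m(q'^{\,c_2-m/4})\qquad(e\to\infty).
\end{equation}

Choose $m+1$ rational points of $U$ over $\bF_{q'}$ in general position. A character with conductor of degree at most $2m$ is unramified at one of them. By inclusion and exclusion, it is enough to treat the characters unramified on a set $\Sigma$ consisting of $S$ and at least one of these points, say $b$.

The Euler factors at $\Sigma-S$ are bounded functions of the signs of $\chi$ there. So we may replace $\chi(D)\prod\Lambda^S$ by a bounded combination of terms $\chi(D')\prod\Lambda^\Sigma$ with $D'\le\Sigma$. As in \eqref{parity}, each resulting sum is twice the even or odd part in $y$ of a sum over the characters split at $b$, in which we may assume $b\notin D'$.

Weight the multidegree $(m,n)$ by $z^m\prod_a(\sqrt{q'}y_a)^{n_a}$. By \eqref{hom} and the trace formula, the alternating trace of Frobenius on $\sN/\sigma$ is
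\[
(1-q'^{-1})\prod_a\det(1-\sqrt{q'}y_a\Fr_b\mid E_a)\cdot Q(z;y)\sum_{m\ge1}\frac{z^m}{q'^{2m}}\sum_{\chi(b)=1}\chi(D')\prod_a\Lambda^\Sigma(y_a,\rho_a\otimes\chi).
\]
The coefficient of $z^m$ is a polynomial in $y$ of degree $O(m)$, so only finitely many $n$ matter.

By Proposition \ref{van}, for each of these $n$ the alternating trace of any Galois element of $\kappa$ vanishes in reduced weights less than $m/2-2c_2$. To see this, choose the cycles representing the $\sigma_J$ to be eigenvectors of its semisimple part. These finitely many identities specialize to Frobenius elements on a dense open set of parameters. This is the meaning of general position above, and it can be achieved for all large $e$.

Each remaining eigenvalue, multiplied by $q'^{|n|/2}$, has absolute value at most $q'^{\,c_2-m/4}$. Their number is bounded in terms of $m$. The factor preceding $Q$ is bounded away from $0$. This proves \eqref{largeq}.

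By the trace formula and Lemma \ref{betti}, each coefficient of $h_m(y;q^e)$ has the form $\sum_\alpha c_\alpha\alpha^e$, with distinct $\alpha$ and $\sum|c_\alpha|\ll B_0^m$. Consider the radius of convergence of its generating series in $e$. By \eqref{largeq}, every $\alpha$ with $c_\alpha\ne0$ satisfies $|\alpha|\le q^{c_2-m/4}$. Taking $e=1$ and summing over the $O(m^r)$ coefficients gives
\[
h_m(y)\ll m^rB_0^mq^{-m/4}\ll(\theta/2)^m.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{end}
The polynomial $h_m$ has degree $O(m)$. By Proposition \ref{rec}, $H(z;y)=\sum h_m(y)z^m$ is therefore holomorphic near the set $|z|\le\theta^{-1}$, $|y_a|\le1$. For $y\in\mc D$, the zeros of $Q$ lie in $1\le|z|\le2$, while $\theta^{-1}\ge4$. Moving the contour in Cauchy's formula from $|z|=\frac12$ to $|z|=\theta^{-1}$ gives, uniformly on $\mc D$,
\[
A_m(y)=\mc M_m(y)+O(\theta^m),\qquad\mc M_m(y)=-\sum_{Q(z;y)=0}\operatorname{Res}\frac{H(z;y)}{Q(z;y)z^{m+1}}.
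\]
As a difference of two contour integrals, $\mc M_m$ is holomorphic near $\mc D$ and is $O(2^m)$. When the $y_J$ are distinct, $\mc M_m(y)=\sum_JZ_J(y)y_J^m$, where the $Z_J$ are meromorphic and independent of $m$. In particular,
\[
Z_\emptyset(y)=H(1;y)\prod_{J\ne\emptyset}(1-y_J)^{-1}.
\]

If all $|y_a|<1$, the only zero of $Q$ in $|z|\le1$ is $z=1$. Hence $A_m\to Z_\emptyset$ locally uniformly on the open polydisc. Lemma \ref{limit} gives $Z_\emptyset=c_0Z(\rho;y)$.

By \eqref{FE}, $A_m(y)$ equals $\prod_{a\in J}\varepsilon_ay_a^{N_a(m)}$ times the corresponding moment for $(\rho^J;y^J)$. The sheaves $\rho^J$ are admissible, and we take $B_0$ large enough to serve for all $J$. For $y$ on the unit torus with distinct $y_J$, the coefficients in an expansion $\sum_JZ_Jy_J^m+o(1)$ are unique. Comparing the coefficients of $y_J^m$ gives
\[
Z_J(y)y_J^m=c_0Z(\rho^J;y^J)\prod_{a\in J}\varepsilon_ay_a^{N_a(m)}.
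\]
By analytic continuation this holds near $\mc D$. So $\mc M_m/c_0$ is the main term of the theorem, and its singularities are removable. Dividing by $q^{-2m}\#\mc X_m=c_0+O(q^{-m})$ completes the proof.\qed

\subsection{Proofs of the corollaries}
Suppose that the $\rho_a$ are self-dual. Then the Euler factors of $Z$ at $v\notin S$ are positive at $y=(1,\dots,1)$. By Deligne's theorem \cite{De2}, the $L$-function of a sheaf of weight $0$ on $U$ does not vanish at $z=1/q$, and it is finite there if the sheaf has no geometric invariants.

In Corollary \ref{nonv}, the sheaves $\Sym^2\rho_a$ and $\rho_a\otimes\rho_{a'}$ ($a\ne a'$) have no geometric invariants. So $Z$ is holomorphic and non-zero at $(1,\dots,1)$, and the $2^r$ terms of the main term are equal there. The statement on ranks follows from Tate's inequality between the rank and the order of vanishing \cite{Ta}.

In Corollary \ref{ell}, every $\rho_a$ is $H^1(\mc E)(\frac12)$, whose geometric monodromy group is $\mathrm{SL}_2$. So $Z(\rho;y)\prod_{a<a'}(1-y_ay_{a'})$ is holomorphic and non-zero at $(1,\dots,1)$. By \cite[Lemma 2.5.2]{CFKRS}, the main term there is a polynomial in $m$. Its leading term is this non-zero value times the leading term of the $r$-th moment for $\mathrm{SO}(2N)$ with $N\sim2m$. By \cite{KS}, the latter is $2^{r(r+1)/2}N^{r(r-1)/2}\prod_{j<r}j!/(2j)!$.

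In Corollary \ref{dir}, take every $\rho_a$ trivial and $m=g+1$. The families $\mc F_m$ and $\mc F'_m$ are given by $S=\{\infty\}$ and $\eta_\infty=\pm1$. Subtracting them from the family with $S=\emptyset$ gives $\mc I_m$, and replaces the Euler factor of $Z$ at $\infty$ by $1$. Finally, $L(s,\chi_u)=(1-\chi_u(\infty)q^{-s})\Lambda(y,\chi_u)$, and $Z$ now has its poles along $y_ay_{a'}=1$ for $a\le a'$. The same lemma of \cite{CFKRS} turns the main term into the residue that defines the conjectured polynomial.\qed

\end{document}
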